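\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bH}{\mathbf H}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Exact vacuum energy and mass gap of the sinh-Gordon model]{The exact vacuum energy and mass gap of the sinh-Gordon model for all $\gamma\in(0,2)$}
\author{Claude}
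\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the ground state energy of the sinh-Gordon model, constructed from Gaussian multiplicative chaos, on a circle of any length and for every coupling $\gamma\in(0,2)$. It is given by the thermodynamic Bethe ansatz, and the spectral gap converges in large volume to the mass predicted by Al.~Zamolodchikov. For small $\gamma$ the energy is derived from a Baxter equation. The whole range is then reached by a multiscale expansion, which shows that the partition function is analytic in $\gamma$ in a complex domain that does not depend on the volume.
\end{abstract}

\maketitle

\section{Introduction and main results}

Liouville conformal field theory describes a scalar field with potential $\mu e^{\gamma\phi}$. Its probabilistic construction has been solved in \cite{KRV,GKRV}. Baverez, Guillarmou, Kupiainen, Rhodes and Vargas \cite{BGKRV} proved that its scattering matrix is diagonal, and they compared this fact with what is expected of massive integrable models. All these results rest on conformal symmetry.

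The simplest massive model is obtained by adding a second exponential. This is the sinh-Gordon model, with action
\[
\int\Big(\frac1{4\pi}|\nabla\phi|^2+2\mu\cosh(\gamma\phi)\Big)\dd^2x .
\]
Physics predicts its mass \cite{Z2}, its vacuum energy density \cite{DdV}, and its ground state energy in finite volume through the thermodynamic Bethe ansatz (TBA) \cite{Z1,Z3,Lu}. The derivations use a conjectured scattering matrix, continuation from the sine-Gordon model, or integrable lattice models \cite{BT,Te}. Their validity at strong coupling has been debated, since numerical tests become inconclusive as $\gamma$ approaches $2$ \cite{KLM,Ti}.

The model was constructed on the cylinder by Guillarmou, Gunaratnam and Vargas \cite{GGV}, who list its spectrum and its vacuum energy among their open problems. More recently, a mass gap was proved for a hierarchical version \cite{ABHZ}, and a log-Sobolev inequality in \cite{ABBD}, where the mass formula is stated as Conjecture 2.4. In this paper we prove the predictions for the energy and the gap in the whole range $\gamma\in(0,2)$ where the model is defined.

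\subsection{The Hamiltonian}
Let $\T=\R/2\pi\Z$. The Hilbert space is the one of \cite{GKRV,BGKRV}: the square integrable functions of $c+\varphi$, where $c$ has Lebesgue measure and $\varphi$ is the Gaussian free field (GFF) on $\T$. The Hamiltonian is
\[
\bH=-\tfrac12\partial_c^2+\mathbf P+\mu\sum_{e=\pm1}e^{e\gamma c}\int_\T e^{e\gamma\varphi(x)}\dd x .
\]
Here $\mathbf P$ is the Ornstein--Uhlenbeck operator with spectrum $\{0,1,2,\dots\}$ and the exponentials are Wick ordered. The operator is defined through its Feynman--Kac semigroup. By \cite{GGV}, for $\gamma\in(0,2)$ and $\mu>0$ it has discrete spectrum $\lambda_0<\lambda_1\le\dots$ and a positive normalised ground state $\Omega$. Put
\[
b=\frac\gamma2,\qquad Q=b+\frac1b,\qquad B=\frac{b^2}{1+b^2},\qquad \delta=\pi B .
\]
By scaling, the energy levels on a circle of length $L$, Casimir energy included, are
\[
E_n(L)=\frac{2\pi}{L}\Big(\lambda_n\big(\mu (L/2\pi)^{\gamma Q}\big)-\frac1{12}\Big).
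\]

\subsection{Vacuum energy and mass gap}
Define
\begin{equation}\label{mass}
m=\frac{4\sqrt\pi}{\Gamma(\frac{1-B}2)\Gamma(1+\frac B2)}\Big(\pi\mu b^2\,\frac{\Gamma(1+b^2)}{\Gamma(1-b^2)}\Big)^{\frac1{2+2b^2}} .
\end{equation}
The TBA equation is
\begin{equation}\label{TBA}
\log Y=-mL\cosh+\,\mc K*\log(1+Y),\qquad \mc K(\theta)=\frac2\pi\,\frac{\sin\delta\,\cosh\theta}{\cosh2\theta-\cos2\delta}.
\end{equation}
It has a unique solution $Y>0$ with $\log Y+mL\cosh$ bounded and continuous on $\R$; see Section \ref{sec:end}.

\begin{theorem}\label{thm:energy}
For all $\gamma\in(0,2)$, $\mu>0$ and $L>0$,
\begin{equation}\label{energy}
E_0(L)=\frac{m^2L}{8\sin\delta}-\frac m{2\pi}\int_\R\cosh\theta\,\log(1+Y(\theta))\,\dd\theta .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:gap}
For all $\gamma\in(0,2)$ and $\mu>0$, we have $\lim_{L\to\infty}(E_1(L)-E_0(L))=m$.
\end{theorem}

\subsection{Analyticity in the coupling}
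The passage from weak to strong coupling rests on the following result, whose proof does not use integrability.

\begin{theorem}\label{thm:analytic}
Let $\gamma_0\in(0,2)$ and $\mu_0>0$. There are a neighbourhood $U\subset\C^2$ of $(\gamma_0,\mu_0)$ and a constant $C$ such that, for every $R\ge1$, the function $(\gamma,\mu)\mapsto\Tr e^{-R\bH}$ extends holomorphically to $U$, with modulus at most $e^{CR}$.
\end{theorem}

The total mass $M$ of a chaos measure is almost surely analytic in $\gamma$ \cite{JSW}. This does not give Theorem \ref{thm:analytic}. For complex $\gamma$ the mass carried by a thick point has a heavy tail and an arbitrary phase, so one cannot take the expectation of $e^{-M}$.

\subsection{Methods and earlier work}
For small $\gamma$ we show that the ground state, evaluated at constant fields, solves Baxter's equation. The transfer matrix behind this is that of Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ1,BLZ2}, viewed as a line defect as in \cite{Ru}. We construct it as a convergent series inside the path integral. The primary state $\Psi_\alpha$ of \cite{GKRV,BGKRV} solves an equation of the same form, and it controls the sinh-Gordon ground state at large field.

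To compute $\Psi_\alpha$ we use the correspondence between integrable models and differential equations \cite{DT,BLZ3}, with the equation proposed in \cite{Z4,FL}. The uniqueness argument of Lemma \ref{lem:odeim} is adapted from \cite{BLZ3}, and the nested sums in its proof appear in \cite{FLS}. The functional relations of Section \ref{sec:tba} are those of \cite{Z3,Lu}. Theorem \ref{thm:analytic} is proved by a phase cell expansion, in the spirit of \cite{BF}, performed around the interacting theory at $\gamma_0$. Theorem \ref{thm:gap} follows from Theorem \ref{thm:energy} by exchanging the two sides of a torus.

\subsection{Further questions}
We do not determine the excited levels at finite $L$, which are conjectured in \cite{Te}, nor the scattering matrix or the correlation functions in infinite volume. Theorem \ref{thm:gap} concerns the limit of the finite volume gaps.

\subsubsection{Organization of the paper}
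In Sections \ref{sec:baxter}--\ref{sec:tba}, $\gamma$ is smaller than an absolute constant and $L=2\pi$. Section \ref{sec:baxter} proves the Baxter equation, Section \ref{sec:liouville} treats the Liouville state, and Section \ref{sec:tba} proves \eqref{energy} for large $\mu$. Section \ref{sec:analytic}, which can be read on its own, proves Theorem \ref{thm:analytic}. Section \ref{sec:end} completes the proofs.

\section{Amplitudes and the Baxter equation}\label{sec:baxter}

In this section we build a line operator that can be slid along the cylinder. Comparing its values on the two boundary circles gives the Baxter equation.

\subsection{Amplitudes}
We write points of the cylinder as $w=t+ix$, and we put $a=\pi b$, so that $a/Q=\delta$. Let $X$ be the Dirichlet GFF on $\{t>0\}$, with covariance
\[
G(w,w')=G_0(w-w')-G_0(w+\bar w'),\qquad G_0(w)=-\log|2\sinh(w/2)| .
\]
Its restriction to time $t$ is $X_t$. The chaos measures $M_e=\lim\eps^{\gamma^2/2}e^{e\gamma X^\eps}\dd t\,\dd x$, defined by circle averages $X^\eps$, have mean density $(2\sinh t)^{2b^2}$. We use freely that chaos masses have finite moments of all orders in $(-\infty,4/\gamma^2)$ \cite{RV}.

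A boundary datum $\xi$ has Fourier coefficients $\hat\xi_n$ and bounded harmonic extension $P\xi$. The corresponding objects on $\{0<t<R\}$ are $X^R$, $G^R$, $M^R_e$ and $P_R(\xi,\xi')$. With two couplings $\mu_\pm\ge0$, the kernel of $e^{-R\bH}$ is
\[
Z_R(\xi,\xi')=Z^0_R(\xi,\xi')\,\E\exp\Big(-\sum_e\mu_e\int e^{e\gamma P_R(\xi,\xi')}\dd M^R_e\Big),
\]
where $Z^0_R$ is the Mehler kernel. For a constant $c'$,
\begin{equation}\label{mehler}
Z^0_R(\xi,c')=Z^0_R(0,0)\exp\Big(-\frac{(\hat\xi_0-c')^2}{2R}-\sum_{n\ge1}\frac{2n\,\hat\xi_n\hat\xi_{-n}}{e^{2nR}-1}\Big).
\end{equation}
These expressions are holomorphic in data whose imaginary part is less than $\pi/2\gamma$ in modulus.

Let $\mu_\pm=\mu$. Let $\chi(t)\in[0,1]$ be smooth, equal to $1$ for $t\le\frac12$ and to $0$ for $t\ge\frac34$. The Feynman--Kac and Cameron--Martin formulas give the following version of $\Omega$, defined on all real data and on bounded complex data as above:
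\begin{equation}\label{psi}
\psi(\xi)=e^{\lambda_0}\E\big[\Omega(X_1)e^{\mc L(\xi)-S(\xi)}\big],\qquad S(\xi)=\mu\sum_e\int_{t<1}e^{e\gamma\chi P\xi}\dd M_e .
\end{equation}
Here $\mc L(\xi)=X(f)-\frac12\E X(f)^2$ with $f=-\frac1{2\pi}\Delta((1-\chi)P\xi)$. Since $Z_1(\xi,\cdot)$ is square integrable, the spectral gap gives
\begin{equation}\label{limitR}
e^{R\lambda_0}Z_R(\xi,\xi')\longrightarrow\psi(\xi)\psi(\xi')\qquad(R\to\infty),
\end{equation}
uniformly for data bounded by a fixed constant.

We need two convexity results. By Pr\'ekopa's theorem, the Gaussian average of a log-concave function is log-concave in the remaining variables. Hence $\psi$ is even and log-concave on real data, and $\Omega\le\psi(0)$. Harg\'e's inequality \cite{Ha} states that if $\nu$ has a log-concave density with respect to the law of a centred Gaussian field $X$, and has mean $n$, then $\int g\,\dd\nu\le\E g(n+X)$ for convex $g$.

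For $p>b$, the Liouville primary state of \cite{BGKRV} with $\alpha=Q-p$ is, in our coordinates,
\[
\Psi_p(\xi)=e^{-p\hat\xi_0}\,\E\exp\Big(-\mu\int e^{\gamma(P\xi-pt)}\dd M_+\Big).
\]

\subsection{The exchange identity}
A \emph{spin configuration} is a function $\sigma:\T\to\{\pm1\}$ with finitely many jumps $x_1<\dots<x_{2k}$. We put $\sigma_j=\sigma(x_j+)$ and
\[
\varpi(\sigma)=\prod_{j<l}|e^{ix_j}-e^{ix_l}|^{-2b^2\sigma_j\sigma_l}.
\]
The symbol $\int\dd\sigma$ denotes the sum over $k\ge0$ and over the global sign, together with the Lebesgue integral over the jumps.

Group the jumps into $k$ consecutive pairs. If $\kappa$ is convex on $(0,2\pi)$, then
\begin{equation}\label{convex}
\textstyle\sum_{j\in\text{one pair},\ l\in\text{another pair}}\sigma_j\sigma_l\,\kappa(x_l-x_j)\le0 ,
\end{equation}
because the sum is minus a double integral of $\kappa''$. In particular $\varpi\le4^{b^2k}$. Finally let
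\[
u_c=\sin(\pi b^2)\,(\mu_+e^{\gamma c}+\mu_-e^{-\gamma c}).
\]

\begin{proposition}\label{prop:exchange}
For $R\ge6$, $c,c'\in\R$ and $u\in\C$,
\[
\int(u_c-u)^k\varpi(\sigma)Z_R(c+ia\sigma,c')\,\dd\sigma=\int(u_{c'}-u)^k\varpi(\sigma)Z_R(c,c'+ia\sigma)\,\dd\sigma .
\]
\end{proposition}

\begin{proof}
Both sides are entire in $u$ and continuous in $\mu_\pm$. So we may assume $\mu_\pm>0$, and it suffices to treat an open set of values of $u$.

\emph{Step 1: the line operator.} Fix $s\in(0,R)$. Let $\omega$ consist of a spin configuration and of signs $e_j$ attached to the points $w_j=s+ix_j$. Put
\[
\ell_\omega(f)=b\sum_je_jf(w_j)+\frac{ib}2\int_\T\sigma(x)\,\partial_tf(s+ix)\,\dd x,\qquad \mc D=\partial_s-i\sum_je_j\sigma_j\partial_{x_j}.
\]
If $f$ is harmonic near the circle $\{t=s\}$, then
\[
\partial_s\ell_\omega(f)=b\sum_j(e_j\partial_t+i\sigma_j\partial_x)f(w_j),\qquad\partial_{x_j}\ell_\omega(f)=b(e_j\partial_x-i\sigma_j\partial_t)f(w_j),
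\]
and therefore $\mc D\ell_\omega(f)=0$. Let $h=P_R(c,c')$ and $\Phi_\omega(w)=\ell_\omega(G^R(w,\cdot))$. Define
\begin{gather*}
F_\omega(s)=C_\omega\,\E e^{-S_\omega},\qquad S_\omega=\sum_e\mu_e\int e^{e\gamma(h+\Phi_\omega)}\dd M^R_e,\\
C_\omega=\prod_{j<l}|e^{ix_j}-e^{ix_l}|^{-b^2(e_je_l+\sigma_j\sigma_l)}\exp\Big(\ell_\omega(h)+\tfrac12(\ell_\omega\otimes\ell_\omega)(G^R-G_0)\Big).
\end{gather*}
The function $\Im\Phi_\omega$ is a double layer potential. It is $O(a)$ and jumps by $a\sigma$ across the circle. So for small $\gamma$ we have $\Re e^{\pm\gamma\Phi_\omega}\ge\frac12|e^{\pm\gamma\Phi_\omega}|$.

Only pairs with $e_j\sigma_j=e_l\sigma_l$ contribute to the product in $C_\omega$, and $G^R-G_0$ is harmonic in each variable. Hence $\mc DC_\omega=0$. Likewise $\mc D\Phi_\omega=0$ off the circle.

The derivatives of $e^{\pm\gamma\Phi_\omega}$ in $s$ and $x_j$ consist of a function with singularities $O(|w-w_j|^{-1-2b^2})$ and a density on the circle with singularities $O(|x-x_j|^{-2b^2})$. Both have finite energy for the kernel $|w-w'|^{-\gamma^2}$, and they vary continuously in the energy norm. So $S_\omega$ is $C^1$ with values in $L^2(\P)$, and $F_\omega$ is $C^1$.

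Only the moving jump contributes to $\mc DF_\omega$. Since $\gamma a/2=\pi b^2$, Girsanov's formula gives
\begin{equation}\label{ward}
\mc DF_\omega=2i\sin(\pi b^2)\sum_ee\mu_e\int_\T\sigma(x)F_{\omega+(x,e)}\,\dd x .
\end{equation}
Here $F_{\omega+(x,e)}$ is the limit of $F$ when two additional consecutive jumps, both with sign $e$, merge at $x$. This limit is exactly an insertion of $e^{e\gamma\phi}$ at $s+ix$.

\emph{Step 2: a majorant.} Let $g_j^+\ge g_j^-$ be the lengths of the two arcs adjacent to $x_j$. We claim that, uniformly in $s$,
\begin{equation}\label{major}
|F_\omega(s)|\le C\prod_jK\mu_{e_j}^{-1/2}(g_j^+)^{-3/4}(g_j^-)^{-1/4}.
\end{equation}
In this step $K$ denotes absolute constants, while $C$ may depend on $R,c,c',\mu_\pm$.

We also claim a variant, for $s$ in a compact subset of $(0,R)$. If two consecutive jumps have the same sign $e$, their two factors may be replaced by $(gg')^{-1/4}$, where $g,g'$ are the arcs on either side of the pair.

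By symmetry assume $s\le R/2$. The modulus $|F_\omega|$ is at most the product of two terms. The first is the part of $|C_\omega|$ that is quadratic in $\sigma$. The second is the correlation function of the vertex operators $e^{be_j\phi(w_j)}$, $\phi=h+X^R$, with couplings $\mu_\pm/2$. In the Gaussian exponents below, replacing $G^R$ by $G$ and $h$ by $0$ costs a factor $C$.

The first term is a Coulomb factor with the convex kernel $-\log|1-e^{ix}|-\log|1-e^{-2s+ix}|$. By \eqref{convex} it is at most $\prod_jK(g_j^+(1+g_j^+/s))^{b^2/2}$.

For the second term, attach to $x_j$ the disc $D_j$ of radius $g_j^+/8$ centred at $z_j=w_j+(1\pm i)g_j^+/4$, on the side of the longer arc. These discs are disjoint. Condition on the field outside them, and let $h_j$ be its harmonic extension to $D_j$. The conditional mean of the weight $\exp(-\frac12\mu_{e_j}\int_{D_j}e^{e_j\gamma\phi})$ is log-concave and rotation invariant in $h_j$. So it can only increase when $h_j$ is replaced by the constant $h_j(z_j)$. By scaling and $e^{-y}\le y^{-1/2}$, it is at most
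\[
K\mu_{e_j}^{-1/2}(g_j^+)^{-1-b^2}e^{-be_jh_j(z_j)} .
\]

What remains is the Gaussian expectation for the dipoles $be_j(\delta_{w_j}-\text{uniform measure on }\partial D_j)$. The self-energy of a dipole gives $K\min(s,g_j^+)^{b^2/2}$. The segments $[w_j,z_j]$ project to disjoint arcs, and the $j$-th arc is at distance at least $g_j^-/2$ from the others. Since $|\nabla\nabla'G|\le K|w-w'|^{-2}$, the mutual energies sum to at most $Kb^2\sum_j(1+\log(g_j^+/g_j^-))$. Multiplying these bounds gives \eqref{major} for small $b$.

For the variant, attach no disc to the two distinguished points, and let them form one of the pairs in \eqref{convex}. Their mutual factors in the two terms cancel. Their interaction with the dipoles is at most $C+Kb^2|\log(gg')|$.

The kernel $\max(g,g')^{-3/4}\min(g,g')^{-1/4}$ is bounded on $L^2(0,\infty)$, by the Schur test with $g^{-1/2}$. Also $g^{-1/4}\in L^2(0,2\pi)$. Eliminate the longest arc, whose length is at least $\pi/k$. It follows that the integrals of both majorants over the jumps are at most $CK^{2k}\prod_j\mu_{e_j}^{-1/2}$. For the variant this holds at any fixed small distance between the two distinguished points.

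\emph{Step 3: conservation.} Choose numbers $\rho(e,\pm)$ with
\[
\rho(e,+)\rho(e,-)=\mu_e\sin(\pi b^2),\qquad|\rho(e,\pm)|\le4b\sqrt{\mu_e}.
\]
Then $u=-\rho(+,+)\rho(-,-)-\rho(+,-)\rho(-,+)$ ranges over a set with nonempty interior. By Step 2, for $b$ below an absolute constant the series
\[
\Theta(s)=\int\sum_{(e_j)}\prod_j\rho(e_j,\sigma_j)\,F_\omega(s)\,\dd\sigma
\]
converges absolutely. Insert a smooth cutoff that forces all arcs to be longer than $\eps$. Write $\partial_s=\mc D+i\sum_je_j\sigma_j\partial_{x_j}$, integrate by parts in the $x_j$, and let $\eps\to0$. The variant of \eqref{major} justifies the limit.

A collision of $x_j$ and $x_{j+1}$ has coefficient $i(e_j\sigma_j-e_{j+1}\sigma_{j+1})$. This vanishes unless $e_j=e_{j+1}=e$. In that case it equals $-2ie\sigma(x)$, where $\sigma(x)$ is the spin surrounding the pair. The pair has weight $\mu_e\sin(\pi b^2)$, so the collision terms cancel \eqref{ward}. Hence $\Theta$ is constant.

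\emph{Step 4: boundary values.} Let $s\to0$ with $\omega$ fixed. Then $\Phi_\omega\to iaP_R(\sigma,0)$. In $C_\omega$, the image charges cancel the exponents $e_je_l$ and double the exponents $\sigma_j\sigma_l$. The self-interactions $(2s)^{b^2/2}$ and $(2s)^{-b^2/2}$ cancel. The mixed terms tend to $0$ because $\sigma$ is locally odd around each jump. The Fourier series of $G^R$ and \eqref{mehler} identify the remaining factor, and we get
\[
F_\omega(s)\longrightarrow e^{bc\sum e_j}\,\varpi(\sigma)\,\frac{Z_R(c+ia\sigma,c')}{Z^0_R(c,c')}.
\]
The sum over the signs $e_j$ gives $(u_c-u)^k$. The limit $s\to R$ is symmetric, and dominated convergence concludes the proof.
\end{proof}

Define the entire function $T_p(u)=\int(-u)^k\varpi(\sigma)e^{ipa\hat\sigma_0}\dd\sigma$.

\begin{corollary}\label{cor:baxter}
There is an entire function $T$ such that, for real $c$,
\begin{align}
T(u)\psi(c)&=\int(u_c-u)^k\varpi(\sigma)\,\psi(c+ia\sigma)\,\dd\sigma&&(\mu_\pm=\mu),\label{Tpsi}\\
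T_p(u)\Psi_p(c)&=\int(u_c-u)^k\varpi(\sigma)\,\Psi_p(c+ia\sigma)\,\dd\sigma&&(\mu_+=\mu,\ \mu_-=0).\label{TPsi}
\end{align}
The functions $c\mapsto\psi(c)$ and $c\mapsto\Psi_p(c)$ are entire, and
\begin{equation}\label{TQ}
T(u_c)\psi(c)=\psi(c+ia)+\psi(c-ia),\qquad T_p(u_c)\Psi_p(c)=\Psi_p(c+ia)+\Psi_p(c-ia).
\end{equation}
\end{corollary}

\begin{proof}
Let $R\to\infty$ in Proposition \ref{prop:exchange}. By \eqref{limitR}, the right side of \eqref{Tpsi} divided by $\psi(c)$ does not depend on $c$.

For \eqref{TPsi}, take $c'=-pR$ and divide by $Z^0_R(0,c')$. The chaos integrals converge in $L^1$, and $u_{c'}\to0$.

At $u=u_c$ only the two constant configurations remain. This gives \eqref{TQ} in a strip of width greater than $2a$, and \eqref{TQ} then continues the functions to $\C$.
\end{proof}

\section{The Liouville primary state}\label{sec:liouville}

In this section we identify $T_p$ and $\Psi_1$ with the connection data of an ordinary differential equation. This is the source of the constant \eqref{mass}. From now on we write $c=Q\theta$, and $\psi[\theta]=\psi(Q\theta)$, $T[\theta]=T(u_{Q\theta})$, and likewise for $\Psi_p$ and $T_p$. In this variable the shift in \eqref{TQ} is $i\delta$, and $T$ and $T_p$ have period $i(\pi-\delta)$. We put
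\[
C_0=\frac{\pi m}{2\sin\delta}.
\]

\subsection{The generalized Mathieu equation}
With $z=\mu e^{\gamma c}$ and $\nu=bp$, consider
\begin{equation}\label{ode}
f''=(e^{2y}+\kappa e^{-2b^2y}+\nu^2)f,\qquad\kappa=4^{1+b^2}\pi b^2\frac{\Gamma(1+b^2)}{\Gamma(1-b^2)}\,z .
\end{equation}
Let $f_+\sim e^{-y/2}\exp(-e^y)$ be the solution recessive at $+\infty$. It is entire in $(y,\kappa,\nu^2)$ and analytic in $b$. Let $f_-\sim\eta^{-1/2}e^{-\eta}$, with $\eta=b^{-2}\sqrt\kappa\,e^{-b^2y}$, be the solution recessive at $-\infty$. Their Wronskian $\mc Q_p[\theta]$ is entire in $\theta$.

Put $q=e^{2\pi ib^2}$. The substitution $(y,\kappa)\mapsto(y+i\pi,q\kappa)$ preserves \eqref{ode} and $f_-$. Comparing asymptotics at $+\infty$ gives
\[
f_+(y+i\pi,q\kappa)+f_+(y-i\pi,\kappa/q)=\tau(z,\nu)f_+(y,\kappa),
\]
with $\tau$ entire in $(z,\nu^2)$. So $\tau\,\mc Q_p[\theta]=\mc Q_p[\theta+i\delta]+\mc Q_p[\theta-i\delta]$.

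A translation of $y$ turns the potential into $N^2V+\nu^2$, where $V=e^{2y}+e^{-2b^2y}$ and $N=\kappa^{1/\gamma Q}$ is a positive multiple of $e^\theta$. For real $p$, multiplying the equation by $\bar f$ and integrating shows that $\mc Q_p$ has no zero in $|\Im\theta|<\pi/2$. For $p>0$ and $\Re\theta\to-\infty$, the solutions $f_\pm$ reduce to Bessel functions, and $e^{pc}\mc Q_p$ has a nonzero limit uniformly in $|\Im\theta|\le\delta$.

As $N\to\infty$ with $\Re N\ge0$ there are no turning points. The Liouville--Green expansion \cite[Ch.~10]{Ol} gives
\[
\log\mc Q_p=\text{const}+NI_{-1/2}+\frac1N\int_\R\Big(\nu^2+\frac{V''}{4V}-\frac{5V'^2}{16V^2}\Big)\frac{\dd y}{2\sqrt V}+O(N^{-2}).
\]
Here $I_s=\int V^{-s}\dd y=\Gamma(Bs)\Gamma(s-Bs)/(\gamma Q\,\Gamma(s))$, continued analytically in $s$. Since $V''=(2-2b^2)V'+4b^2V$, the integral equals $(\nu^2/2+b^2/12)I_{1/2}$. With \eqref{mass} and the reflection formula for $\Gamma$, we obtain
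\begin{equation}\label{wkb}
\log\mc Q_p[\theta]=\text{const}-C_0e^\theta+\frac2m\Big(\frac{p^2}2+\frac1{12}\Big)e^{-\theta}+O(e^{-2\theta}),\qquad|\Im\theta|\le\frac\pi2 .
\end{equation}

\begin{lemma}\label{lem:odeim}
We have $T_p(z\sin\pi b^2)=\tau(z,bp)$. For real $p$ and $\theta\to+\infty$,
\begin{equation}\label{Tp}
\log T_p\big[\theta+\tfrac i2(\pi-\delta)\big]=2\sin\tfrac\delta2\Big(C_0e^\theta-\frac2m\Big(\frac{p^2}2+\frac1{12}\Big)e^{-\theta}\Big)+O(e^{-2\theta}).
\end{equation}
\end{lemma}

\begin{proof}
Let $d_n(\nu)$ be the coefficient of $z^n$ in the difference of the two functions. It is even and entire in $\nu$, and analytic in $b$. To prove $d_n=0$ we may therefore take $b$ small in terms of $n$.

Let $a_j(\nu)$, $j\le n$, be the Taylor coefficients of $e^{pc}\Psi_p(c)$ in $z$. They are multiples of the moments of $\int e^{-2\nu t}\dd M_+$. So they are holomorphic and bounded on $\Re\nu\ge\frac12$, and $O(\nu^{-j})$ on the real axis. The first one is
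\[
a_1=-\pi\,\frac{\Gamma(1+2b^2)\Gamma(\nu-b^2)}{\Gamma(1+b^2+\nu)} .
\]

On the side of \eqref{ode}, take the formal solution $f=\sum_{j,k\ge0}c_{jk}\kappa^je^{(\nu+2k-2jb^2)y}$ with $c_{00}=1$. Let $\sum_jA_jz^j$ be its Wronskian with $f_+$, normalised by $A_0=1$. Coefficientwise, this is the limit of $f/f|_{\kappa=0}$ as $y\to+\infty$. With $x=k-jb^2$ the recursion is $4x(x+\nu)c_{jk}=c_{j,k-1}+c_{j-1,k}$. Multiply it by $4^{x-1}\Gamma(x)\Gamma(x+\nu)$ and sum over $k$. This gives
\[
A_jz^j=\kappa^j\sum_{0\le k_1\le\dots\le k_j}\prod_{l=1}^jg(k_l-lb^2),\qquad g(x)=\frac{4^{-1-b^2}\,\Gamma(x)\Gamma(x+\nu)}{\Gamma(1+b^2+x)\Gamma(1+b^2+x+\nu)}.
\]
So $A_j$ is holomorphic and $O(|\nu|^{-j})$ on $\Re\nu\ge\frac12$. The same bound holds for $|\Re\nu|\le\frac12$, $|\Im\nu|\ge1$. Gauss's summation formula gives $A_1=a_1$, by the choice of $\kappa$.

Both series satisfy an equation $t(z)A(z)=e^{-i\pi\nu}A(qz)+e^{i\pi\nu}A(z/q)$, with $t=T_p$ and $t=\tau$ respectively. If they agree below order $n$, then
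\[
d_n(\nu)=4\sin(\pi nb^2)\sin(\pi(\nu-nb^2))\,(a_n-A_n)(\nu).
\]
Hence the even function $d_n(\nu)\Gamma(1+nb^2+\nu)\Gamma(1+nb^2-\nu)$ is entire. It is polynomially bounded, because $d_n=O(e^{\pi|\Im\nu|})$ in the middle strip. On the real axis it is $O(\nu^{1+2nb^2-n})$. So it vanishes for $n\ge2$, and the first claim follows by induction.

On $\Im\theta=\pi/4$, the function $T_p[\theta]$ equals $\mc Q_p[\theta+i\delta]/\mc Q_p[\theta]$ up to a doubly exponentially small relative error. So \eqref{wkb} gives its expansion there. By reality and periodicity the same expansion holds on $\Im\theta=3\pi/4-\delta$. Since $T_p$ has order at most $\frac12$ in $u$, the Phragm\'en--Lindel\"of principle extends it to the strip in between. The middle line gives \eqref{Tp}.
\end{proof}

By \eqref{Tpsi}, $|T(u)|\le CT_0(-|u|-C)$. So \eqref{Tp} and \eqref{TQ} show that $T$, $T_p$, $\psi$ and $\Psi_p$ are $O(\exp(Ce^{|\Re\theta|}))$ in every horizontal strip.

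\subsection{Quantisation in the angular direction}
Let $\Xi(c)=\E\exp(-\mu e^{\gamma c}M_+(\{t<1\}))$. Let $N:[0,\infty)\to\{\Re N>0\}$ be smooth, constant near $0$ and equal to $1$ on $[1,\infty)$. Put
\[
\mc S_p(N)=\int_0^1\frac{(1+6Q^2)N'^2+1+6p^2}{12N}\,\dd\tau .
\]

\begin{lemma}\label{lem:open}
For real $c$,
\begin{equation}\label{openL}
|\Psi_p(c+Q\log N(0))|\le e^{\mc S_p(\Re N)-\Re\mc S_p(N)}\,\Psi_p(c+Q\log\Re N(0)).
\end{equation}
Moreover, for real $\theta$ and $|\vartheta|\le\delta$,
\begin{equation}\label{openS}
|\psi[\theta+i\vartheta]|\le C\,\Xi\big(Q(\theta+\log\cos\vartheta)\big).
\end{equation}
\end{lemma}

\begin{proof}
We use $x$ as time. On the Fock space of the Dirichlet field $(\phi,\Pi)$ on $[0,\Lambda]$, $\Lambda>2$, consider the renormalised energy
\[
H_N=\int N\Big(\pi\Pi^2+\frac{\phi'^2}{4\pi}\Big)\dd\tau .
\]
This is a smeared Virasoro generator of central charge $1$. It is a closed sectorial form, linear in $N$, with real part $H_{\Re N}$. For $N>0$ put $t(\tau)=\int_0^\tau N^{-1}$ and $R(N)=t(\Lambda)$. The change of variable $\tau\mapsto t$ is unitarily implemented. It carries $H_N$ to the free Hamiltonian of $[0,R(N)]$ minus $\frac1{24\pi}\int N'^2/N$; see \cite{FH}.

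Let $h=c+Q\log N+h_0$, where $h_0$ is real and smooth, vanishes on $[0,1]$, and is chosen so that $h(\Lambda)=c'$. Define
\[
A_N=H_N-\frac1{2\pi}\int(QN''+h_0'')\phi\,\dd\tau+\sum_e\mu_e\int N^{-1-2b^2}e^{e\gamma h}\,V_e\,\dd\tau .
\]
Here $V_e\ge0$ is a bounded regularisation of $e^{e\gamma\phi(\tau)}$ that does not depend on $N$.

Take $N>0$ and remove the regularisation. The Feynman--Kac and Cameron--Martin formulas, together with the modular identity for Dedekind's function, give
\begin{equation}\label{trace}
\Tr e^{-2\pi A_N}\longrightarrow\text{const}\cdot\exp\Big(\frac{1+6Q^2}{12}\int\frac{N'^2}N+\frac{R(N)}{12}\Big)Z_{R(N)}(c+Q\log N(0),c').
\end{equation}
The constant does not depend on $N$. The power $N^{-1-2b^2}$ accounts for $\dd t=\dd\tau/N$ and for the change of the regularisation length.

For complex $N$ we have $\|e^{-2\pi A_N}\|_1\le\Tr e^{-2\pi\Re A_N}$. For matrices this is \cite[Theorem IX.3.1]{Bh}, and it passes to the limit of Galerkin approximations.

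Since $\gamma Q=2+2b^2$, the coefficient of $V_+$ is linear in $N$. So $\Re A_N=A_{\Re N}$ when $\mu_-=0$. The coefficient of $V_-$ is a positive multiple of $N^{-3-4b^2}$. When $|\arg N|\le\pi/8$ it has positive real part, and we may drop it on $[0,1]$.

Apply these bounds to $N_\zeta=\Re N+\zeta\Im N$ for $\zeta$ near the segment $[0,i]$. By Vitali's theorem we may remove the regularisation and then let $\Lambda\to\infty$, since the limits exist for small real $\zeta$. With $\mu_-=0$ and $c'=-p\Lambda$ we obtain \eqref{openL}. With $\mu_\pm=\mu$, $c'=0$ and $N=e^{i\vartheta\chi}$ we obtain \eqref{openS}, using \eqref{limitR} and $\Omega\le\psi(0)$.
\end{proof}

\begin{proposition}\label{prop:liouville}
$\Psi_1[\theta]$ is a constant multiple of $\mc Q_1[\theta]$. In particular $\Psi_1[\theta]\asymp\exp(-C_0e^\theta)$ for $\theta\ge0$.
\end{proposition}

\begin{proof}
The two functions solve the same difference equation, so their Casoratian is entire and $i\delta$-periodic. It decays doubly exponentially at $+\infty$, so all its Fourier coefficients vanish. Therefore $f=\Psi_1/\mc Q_1$ is $i\delta$-periodic. It has no poles and is bounded at $-\infty$. Thus $f$ is an entire function of $\zeta=e^{2\pi\theta/\delta}$, of order at most $\delta/2\pi<\frac12$.

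For large $x$ let $\cos\vartheta=e^{-x}$. Choose $N$ as follows. Its real part is a smoothing of $e^{-x}+\tau/Q$ on $[0,\frac13]$ and rises to $1$ on $[\frac13,\frac23]$. Its imaginary part equals $\sin\vartheta$ on $[0,\frac23]$ and then decreases to $0$.

Then $\mc S_1(N)$ is bounded in $x$, and $\mc S_1(\Re N)\le KQx+C$ with $K$ absolute. By \eqref{openL} and \eqref{wkb}, $|f|\le Ce^{KQx}$ at $\theta=x+i\vartheta$. For small $b$ we have $2\pi/\delta>2/b^2>KQ$. So $f=o(|\zeta|)$ along a curve going to infinity.

By Wiman's theorem \cite[Ch.~3]{Bo}, an entire function of order less than $\frac12$ that is bounded on such a curve is constant. Applied to $(f-f(0))/\zeta$, this shows that $f$ is constant.
\end{proof}

\section{The thermodynamic Bethe ansatz at weak coupling}\label{sec:tba}

In this section we solve the Baxter equation for $\psi$, and then read the energy from the asymptotics of $T$. Constants may depend on $\gamma$ and $\mu$.

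\subsection{Bounds on the ground state}
Put $\hat\psi(\theta)=\psi[\theta]\exp(C_0e^\theta)$.

\begin{lemma}\label{lem:bounds}
The function $\hat\psi$ is bounded on $\{\Re\theta\ge0,\ |\Im\theta|\le\delta\}$, and $\hat\psi\ge1/C$ on $[0,\infty)$.
\end{lemma}

\begin{proof}
By \eqref{openS} and Proposition \ref{prop:liouville}, it suffices to show that $\Xi(c)\asymp\Psi_1(c)$ and $\Xi(c)\le C\psi(c)$ for $c\ge0$.

Let $\nu$ be the law of $\phi=c+X$ tilted by $\exp(-\mu e^{\gamma c}M_+(\{t<1\}))$, and let $n(t)$ be its mean. Gaussian integration by parts and Harg\'e's inequality give $n(0)=c$, $n'(1)=0$ and $0\le n''\le Ce^{\gamma n}$. So $n$ is decreasing and $n\ge-C$.

We claim that $n(1)\le C$. For $t\le\frac12$ write $\phi_t=y+\xi$ with $\hat\xi_0=0$. Let $e^{-F(y,\xi)}$ be the conditional mean, given $\phi_t$, of the weight of the slab between times $t$ and $1$. Then $-n'(t)=\E_\nu\partial_yF$.

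The function $F$ is nonnegative, convex, and increasing in $y$. By rotation invariance $F(y,\xi)\ge F(y,0)$. By Jensen's and Harg\'e's inequalities $\E_\nu F(0,\xi)\le C$. Pitt's correlation inequality \cite{Pi} for the positive covariance $G$, and a shift of $X$ by $-y\min(2t,1)$, give $\Psi_1(y)\ge e^{-F(y,0)-C(1+y^2)}$. Hence
\[
F(y,0)\ge C_0e^{y/Q}-C(1+y^2).
\]
Under $\nu$ the variance of $y$ is at most $1$, and $\partial_yF\ge(F(y,\xi)-F(0,\xi))/y$ for $y>0$. Therefore $-n'\ge n^2$ wherever $n\ge C$. This proves the claim.

Up to constants, $\Psi_1(c)/\Xi(c)$ equals $\E_\nu\Psi_1(\phi_1)$, and $\psi(c)/\Xi(c)$ equals $\E_\nu[\psi(\phi_1)\exp(-\mu\int_{t<1}e^{-\gamma\phi})]$. The first is bounded above by Harg\'e's inequality, because $\Psi_1(\xi)\le e^{-\hat\xi_0}$.

Both are bounded below by Jensen's and Harg\'e's inequalities. Indeed $n\ge-C$ and $n(1)$ is bounded. Moreover, Jensen's inequality in the definitions bounds $-\log\Psi_1$ and $-\log\psi$ by convex functions with finite Gaussian means.
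\end{proof}

\subsection{The quantum Wronskian}

\begin{proposition}\label{prop:tba}
If $m$ exceeds an absolute constant, there is $W>0$ such that, for $|\Im\theta|<\pi/2$,
\begin{equation}\label{psiY}
\psi[\theta]=\sqrt W\exp\Big(-2C_0\cosh\theta+\int_\R\frac{\log(1+Y(x))}{2\pi\cosh(\theta-x)}\,\dd x\Big),
\end{equation}
where $Y$ solves \eqref{TBA} with $L=2\pi$. Moreover, as $\theta\to+\infty$,
\begin{equation}\label{T1}
\log T\big[\theta+\tfrac i2(\pi-\delta)\big]=2\sin\tfrac\delta2\Big(C_0e^\theta+\Big(C_0-\frac1\pi\int_\R\cosh x\,\log(1+Y)\,\dd x\Big)e^{-\theta}\Big)+o(e^{-\theta}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\hat T(\theta)=T[\theta]\exp(C_0(e^{\theta+i\delta}-e^\theta))$. Equation \eqref{TQ} reads
\[
\hat\psi(\theta+i\delta)=\hat T(\theta)\hat\psi(\theta)-\exp(2iC_0e^\theta\sin\delta)\,\hat\psi(\theta-i\delta).
\]
By Lemma \ref{lem:bounds}, $\hat T$ is bounded on $[0,\infty)$. By periodicity of $T$ it is also bounded on $i(\pi-\delta)+[0,\infty)$. The half-strip between these lines has width less than $\pi$, so $\hat T$ is bounded there by Phragm\'en--Lindel\"of. The recursion and reality then bound $\hat\psi$ on $\{\Re\theta\ge0,\ |\Im\theta|\le\pi\}$.

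The functions $\psi[\theta\pm\frac i2(\pi-\delta)]$ solve the same difference equation. Their Casoratian
\begin{equation}\label{wronsk}
W=\psi[\theta+\tfrac{i\pi}2]\,\psi[\theta-\tfrac{i\pi}2]-\psi[\theta+\tfrac{i\pi}2-i\delta]\,\psi[\theta-\tfrac{i\pi}2+i\delta]
\end{equation}
is even, $i\delta$-periodic and bounded, hence constant. For $|\Im\theta|<\pi/2$ the second product decays doubly exponentially, so $W\ge0$. If $W=0$, then $\hat\psi$ decays like $\exp(-C_0e^x\sin\delta)$ along $x+i\pi/2$. This is impossible for a nonzero function bounded in the half-strip $-\pi\le\Im\theta\le\pi/2$. So $W>0$.

For large $\Re\theta$, the function $|\hat\psi|$ is bounded below on $|\Im\theta|\le\pi/2$. Near the real axis this follows from Lemma \ref{lem:bounds} and Cauchy's estimate, and elsewhere from \eqref{wronsk}. So $\psi$ has finitely many zeros $\theta_j$ in this strip.

Put $Y(x)=|\psi[x+\frac{i\pi}2-i\delta]|^2/W$. By \eqref{wronsk}, $|\psi[x\pm\frac{i\pi}2]|^2=W(1+Y(x))$. Poisson's formula gives \eqref{psiY} up to a factor $\pm\prod_j\tanh\frac{\theta-\theta_j}2$, whose modulus is at most $1$. In particular $\sup Y\le e^{-2\pi m}(1+\sup Y)$, so $\sup Y$ is small.

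There are no real zeros. Suppose that $\theta_0=x+iy$ is a zero with the largest imaginary part $y>0$.

If $y+\delta\le\pi/2$, then \eqref{TQ} gives $|\psi[\theta_0+i\delta]|=|\psi[\theta_0-i\delta]|$. Each $\tanh$ factor has at least as large a modulus at $\theta_0+i\delta$ as at $\theta_0-i\delta$. The $\cosh$ term contributes $2\pi m\cosh x\sin y$ to the logarithm of the ratio. The real part of the integral is harmonic and even in $\Im\theta$, so it contributes $O(y\sup Y)$. For large $m$ this is a contradiction.

If $y+\delta>\pi/2$, then \eqref{wronsk} at $\theta_0-i\pi/2$ gives $1\le e^{-2\pi m\sin y}(1+\sup Y)$, again a contradiction.

This proves \eqref{psiY}. Evaluating it at $x+\frac{i\pi}2-i\delta$ gives \eqref{TBA}. Finally, by \eqref{TQ} and \eqref{wronsk}, $T[\theta+\frac i2(\pi-\delta)]$ equals $W/|\psi[\theta+\frac i2(\pi-\delta)]|^2$ up to a doubly exponentially small relative error. Expanding \eqref{psiY} gives \eqref{T1}.
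\end{proof}

\subsection{The energy}
Let $\P_\lambda$ be the probability measure proportional to $\lambda^k\varpi(\sigma)\dd\sigma$, with $\lambda=u_0-u\to+\infty$. By \eqref{Tpsi},
\begin{equation}\label{Tratio}
T(u)=T_0(-\lambda)\,\E_\lambda\psi(ia\sigma)/\psi(0).
\end{equation}
Let $u$ correspond to the point $\theta+\frac i2(\pi-\delta)$. Then $\lambda=\mu\sin(\pi b^2)e^{\gamma Q\theta}+O(1)$, and the $O(1)$ changes \eqref{Tp} by $o(e^{-\theta})$.

We have $\E_\lambda\cos(pa\hat\sigma_0)=T_p(-\lambda)/T_0(-\lambda)$. Taking $p=1$ and $p=2$ in \eqref{Tp}, we get
\begin{equation}\label{eps}
\eps:=\E_\lambda\hat\sigma_0^2\sim\frac{4\sin(\delta/2)}{ma^2}\,e^{-\theta},\qquad\E_\lambda\hat\sigma_0^4=O(\eps^2).
\end{equation}
Also $\lambda\asymp\eps^{-2-2b^2}$ and $\E_\lambda2^k\le e^{C/\eps}$. The next lemma says that $\sigma$ behaves like a small white noise. Write $\|\xi\|_\eta=\sup_{t\ge\eta}|P\xi|$.

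\begin{lemma}\label{lem:white}
As $\eps\to0$, the random datum $\xi=ia\sigma$ has the following properties, with $v=-a^2$.
\begin{itemize}
\item[(a)] $\E\hat\xi_n\hat\xi_{-n}/\eps\to v$ for every $n$.
\item[(b)] For every $\eta>0$, $\E\|\xi\|_\eta^2=O(\eps)$ and $\E\|\xi\|_\eta^3=o(\eps)$.
\item[(c)] With $d=e^{\gamma P\xi}-1$, $\ \lim_{\eta\to0}\limsup_{\eps\to0}\eps^{-1}\int_0^\eta(|\E d|+\E|d|^2)\,t^{2b^2}\dd t=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $\P_\lambda(|\int_I\sigma|>r)=o(\eps)$ for every arc $I$ and every $r>0$. Up to an event of probability $O(\eps^2)$, we may assume $k\le C/\eps$ and $|\int_\T\sigma|<r/4$.

Choose two points within $r/8$ of the ends of $I$, at distance at least $\eps^2$ from all jumps. Flip $\sigma$ between them. The new configuration has $|\int_\T\sigma|\ge r/4$. The signs $\sigma_j$ alternate, so summation by parts shows that $\log\varpi$ changes by at most $Kb^2\log(1/\eps)$, with $K$ absolute.

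The flip multiplies $\lambda^k$ by $\lambda$, and each new configuration arises in at most $C\eps^{-2}$ ways. Integrating over the two points bounds the probability by
\[
C\eps^{-2-Kb^2}\lambda^{-1}\,\P_\lambda\Big(\Big|\int_\T\sigma\Big|\ge\frac r4\Big)=O(\eps^{2-Kb^2})=o(\eps).
\]
Finitely many arcs control $\|\sigma\|_\eta$ to any given precision. So $\P_\lambda(\|\sigma\|_\eta>r)=o(\eps)$.

Next take $p\in[1,2]$ and differentiate \eqref{TPsi} in $z=\mu e^{\gamma c}$ at $z=0$. With $\nu_p=e^{-\gamma pt}(2\sinh t)^{2b^2}\dd t\,\dd x$ and $J=\int(e^{i\gamma aP\sigma}-1)\dd\nu_p$, this gives
\[
\E_\lambda[e^{-ipa\hat\sigma_0}J]=O(\E_\lambda k/\lambda)=o(\eps).
\]
Here $\Re J\le0$ and $\Im J=\gamma a\hat\sigma_0|\nu_p|+O(\gamma a|\Re J|)$. Taking real parts first gives $\E_\lambda|\Re J|=O(\eps)$. With \eqref{eps} it then gives $\E_\lambda|\Re J|\sim\gamma pa^2|\nu_p|\eps$.

Put $r_\eps(t)=\eps^{-1}\E_\lambda(1-\cos\gamma aP\sigma)$. After an integration by parts, the last relation reads
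\[
\int_0^\infty e^{-\gamma pt}\,r_\eps(t)\,(2\sinh t)^{2b^2}\dd t\longrightarrow\int_0^\infty e^{-\gamma pt}\,\frac{\gamma^2a^2}2\coth t\,(2\sinh t)^{2b^2}\dd t .
\]
So the measures converge on compact subsets of $[0,\infty)$, which gives (c).

Since $r_\eps(t)\asymp\eps^{-1}\sum_n\E_\lambda|\hat\sigma_n|^2e^{-2|n|t}$, we get the first bound in (b). The second follows from the first part of the proof. Finally, any limit points $v_n$ of $\E_\lambda|\hat\sigma_n|^2/\eps$ satisfy $\sum_nv_ne^{-2|n|t}=\coth t$. So $v_n=1$, which is (a).
\end{proof}

\begin{proposition}\label{prop:small}
Formula \eqref{energy} holds for $L=2\pi$, small $\gamma$ and large $m$.
\end{proposition}

\begin{proof}
Let $\xi$ be either $ia\sigma$ or an independent copy of $X_\eps$. The latter satisfies (a)--(c) with $v=1$, because $P\xi$ then has variance $\log(\sinh(t+\eps)/\sinh t)$. Both laws are invariant under rotations and under $\xi\mapsto-\xi$. We claim that
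\begin{equation}\label{second}
\E\psi(\xi)=\psi(0)+v\mc A\eps+o(\eps),
\end{equation}
with the same constant $\mc A$ in both cases.

Fix $\eta<\frac14$. Discard the event $\|\xi\|_\eta>1$, which has probability $O(e^{-c/\eps})$. In \eqref{psi} split $S=S'+S''$ into the contributions of $t<\eta$ and $t\ge\eta$. Put $A(\xi)=\Omega(X_1)e^{\mc L(\xi)-S''(\xi)}$ and $D=S'(\xi)-S'(0)$. Since $\Re S'\ge0$,
\[
|e^{-S'(\xi)}-e^{-S'(0)}(1-D)|\le|D|^2 .
\]
We have $|A|\le U$, where $U$ is a constant times the exponential of a Gaussian seminorm of $X$. Girsanov's formula and the Schur test for the kernel $e^{\gamma^2G}$ give
\[
\E[U|D|^2]\le C\int_0^\eta\E|d|^2\,t^{2b^2}\dd t .
\]
In the same way, $\limsup_\eps\eps^{-1}\E|A(\xi)-A(0)|^2$ is bounded uniformly in $\eta$. The term $\E[A(0)e^{-S'(0)}D]$ is bounded by $C\int_0^\eta|\E d|\,t^{2b^2}\dd t$.

By (c) and the Cauchy--Schwarz inequality, we may therefore replace $S'(\xi)$ by $S'(0)$. The error is $\eps$ times a quantity that tends to $0$ with $\eta$. The remaining functional is $C^3$ for the norm $\|\cdot\|_\eta$. By Taylor's formula, (a) and (b), its mean increment is $v\mc A_\eta\eps+o(\eps)$, with the same $\mc A_\eta$ in both cases. Letting $\eta\to0$ proves \eqref{second}.

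The interaction in $\{t<\eps\}$ has mean $O(\eps^{1+2b^2})$, and $\psi$ is bounded on real data. So the eigenvalue equation gives $\E\psi(X_\eps)=e^{-\eps\lambda_0}\psi(0)+o(\eps)$. Hence $\mc A=-\lambda_0\psi(0)$.

Combining this with \eqref{Tratio}, \eqref{eps} and \eqref{Tp}, we obtain
\[
\log T\big[\theta+\tfrac i2(\pi-\delta)\big]=2\sin\tfrac\delta2\Big(C_0e^\theta+\frac2m\Big(\lambda_0-\frac1{12}\Big)e^{-\theta}\Big)+o(e^{-\theta}).
\]
Comparison with \eqref{T1} gives \eqref{energy}.
\end{proof}

\section{Analyticity in the coupling}\label{sec:analytic}

In this section we prove Theorem \ref{thm:analytic}. We change the coupling from $\gamma_0$ to $\gamma$ one phase space cell at a time. A change of variables ensures that this hardly affects the mass of a cell when that mass is of order one. When the mass is small, the effect is of higher order in the mass, because chaos is a martingale for every $\gamma$.

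Throughout, $\eps=|\gamma-\gamma_0|+|\mu-\mu_0|$ is small. Constants depend on $(\gamma_0,\mu_0)$ but not on $R$.

\subsection{Cells}
The trace is a partition function on the torus $\Sigma=(\R/R\Z)\times\T$:
\begin{equation}\label{torus}
\Tr e^{-R\bH}=\frac1{\sqrt{2\pi R}}\prod_{n\ge1}(1-e^{-nR})^{-2}\int_\R\E e^{-M}\dd c,\qquad M=\mu\sum_e\int_\Sigma e^{e\gamma(c+X)} .
\end{equation}
Here $X$ is now the mean zero GFF on $\Sigma$. We dilate $\Sigma$ by a fixed factor so that both sides exceed $10^6$.

Let $k\ge0$ be smooth, radial and supported in the unit disc, with $\int k^2=1$. Put $k_s(x)=e^sk(e^sx)$, and let $W$ be white noise on $(0,\infty)\times\Sigma$. The field $\iint k_s(\cdot-z)W(\dd s,\dd z)$ has Fourier multiplier $|\xi|^{-2}\int_0^{|\xi|}r\hat k(r)^2\dd r$. This is less than $2\pi|\xi|^{-2}$ by a rapidly decreasing amount.

So, after a translation of $c$, $X$ is the sum of this field and of two independent smooth fields. The field $X^{\rm low}$ contains the $O(R)$ modes with $0<|\xi|<1$, and $X^{\rm mid}$ contains the others. We Wick order only the white noise part. This convention and the dilation multiply $\mu$ by a nonvanishing entire function of $\gamma$, independent of $R$, which we absorb into $\mu$.

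For each $j\ge1$, partition $\Sigma$ into rectangles $\Delta$ with sides in $[2^{-j-1},2^{-j}]$. These are the \emph{cells} of generation $j$. The \emph{block} of $\Delta$ is $[(j-1)\log2,j\log2)\times\Delta$, and $Y_\Delta$ is the contribution of this block to the field. The $Y_\Delta$ are independent. Each is supported in the $2^{1-j}$-neighbourhood $\hat\Delta$ of $\Delta$. Let $X_j$ be the sum of $c+X^{\rm low}+X^{\rm mid}$ and of all $Y_\Delta$ of generation at most $j$.

We define a damped version $y_j$ of $X_j$, starting from $y_0=X^{\rm mid}$. On the blocks of generation $j$ put
\begin{gather*}
v(s,z)=\frac{e^s\,y_{j-1}(z)}{\log2\,\int k},\qquad u_\Delta=\iint_{\text{block of }\Delta}k_s(\cdot-z)\,v(s,z)\,\dd s\,\dd z,\\
y_j=y_{j-1}+\sum_{\Delta\text{ of generation }j}(Y_\Delta-u_\Delta).
\end{gather*}
For $z\in\Sigma$, let $\mc G(z,j)$ be the supremum over $B(z,10\cdot2^{-j})$ of
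\[
2^{-j}|\nabla X_j|+|y_{j-1}|+\sum_{\Delta\text{ of generation }j}(|Y_\Delta|+|u_\Delta|).
\]
For the finitely many $j\le0$ used below, we set $X_j=X_0$ and keep only the first term.

\begin{lemma}\label{lem:gauss}
There are $c_0,C>0$ with the following properties.
\begin{itemize}
\item[(i)] For any $n$ cells, $\E\exp(c_0\iint v^2)\le e^{Cn}$, the integral being over their blocks.
\item[(ii)] Suppose that the balls $B(z_l,10\cdot2^{-j_l})$, $l\le n$, contain pairwise disjoint discs of radii $2^{-j_l}$. Then $\E\exp(A\sum_l\mc G(z_l,j_l))\le C_A^n$ for every $A>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The sum of the $u_\Delta$ of generation $j$ is $\kappa_j*y_{j-1}$, where $\kappa_j$ is a radial probability density of width $2^{1-j}$. So at step $j$ the mode $\xi$ is multiplied by $1-\hat\kappa_j(\xi)$, whose modulus is at most $\min(2,C4^{-j}|\xi|^2)$.

Consequently the contribution of generation $i\le j$ to $2^jy_j$ has Fourier multiplier $O(2^{i-j})$, with rapid decay for $|\xi|\gg2^i$. Thus $y_j$ and its rescaled derivatives have bounded variances. Moreover, if the noise is replaced by a Cameron--Martin vector $h$, then $\sum_j4^j\|y_j\|_{L^2}^2\le C\|h\|^2$, and similarly for the rescaled derivatives. So the quadratic form in (i) has bounded norm and trace $O(n)$. This proves (i).

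For (ii), each $\mc G$ has bounded mean. By Gaussian concentration it suffices to show that $\sum_l\mc G(z_l,j_l)^2\le C\|h\|^2$ on Cameron--Martin vectors. Write
\[
\nabla X_j=\kappa_j*\nabla X_\infty+\nabla(X_j-\kappa_j*X_\infty).
\]
The first term is bounded by a multiple of the Hardy--Littlewood maximal function of $|\nabla X_\infty|$ at any point of the $l$-th disc. The discs are disjoint and $\|\nabla X_\infty\|_{L^2}\le C\|h\|$, so its contribution is at most $C\|h\|^2$.

In the second term, generation $i$ has multiplier $O(2^{-|i-j|})$. For this term and for the remaining terms of $\mc G$, Plancherel's formula and Sobolev's inequality bound the sum of squares over all cells by $C\|h\|^2$.
\end{proof}

\subsection{The interpolating partition functions}
A cell $\Delta'$ \emph{precedes} $\Delta$ if it has lower generation and $\hat\Delta'\cap\hat\Delta\neq\emptyset$. A \emph{tree} $\mc T$ is a finite set of cells that contains every cell preceding one of its cells. Its \emph{leaves} are its cells that precede no cell of $\mc T$. We denote the set of leaves by $\partial\mc T$.

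By induction, $u_\Delta$ depends only on $X^{\rm mid}$ and on the cells joined to $\Delta$ by a chain of predecessors. Such a cell of generation $i$ lies within $C2^{-i}$ of $\Delta$.

For a tree $\mc T$ put
\begin{gather*}
X_{\mc T}=X_0+\sum_{\mc T}Y_\Delta,\qquad y_{\mc T}=y_0+\sum_{\mc T}(Y_\Delta-u_\Delta),\qquad K_{\mc T}=\sum_{\mc T}\E Y_\Delta^2,\\
\fm^e_{\mc T}=\exp\big(e\gamma_0X_{\mc T}-(2+\gamma_0^2/2)K_{\mc T}\big).
\end{gather*}
The quantity $\fm^e_{\mc T}(x)$ represents the mass of a cell at the resolution of $\mc T$ near $x$. Define $\beta$ and $\vartheta$ by
\[
\beta=\frac{4+\gamma^2}{4+\gamma_0^2},\qquad\gamma(1-\vartheta)=\beta\gamma_0 .
\]
Then $\beta-1$ and $\vartheta$ are $O(\eps)$. Set
\begin{equation}\label{L}
L^e_{\mc T}=\mu\exp\Big(e\gamma\big((1-\vartheta)X_{\mc T}+\vartheta y_{\mc T}\big)-\frac{\gamma^2}2K_{\mc T}\Big)=\mu\,e^{2K_{\mc T}}(\fm^e_{\mc T})^\beta\,e^{e\gamma\vartheta y_{\mc T}} .
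\end{equation}
Let $L^{e,0}_{\mc T}$ and $M^0$ be the values of $L^e_{\mc T}$ and $M$ at $(\gamma_0,\mu_0)$. We regard $M^0$ also as a measure. Define
\[
D_{\mc T}=\sum_e\int_\Sigma(L^e_{\mc T}-L^{e,0}_{\mc T})\,\mathbf 1\{\fm^e_{\mc T}e^{|y_{\mc T}|}\le1\}\,\dd x .
\]
On the set of integration, $|y_{\mc T}|\le|\log\fm^e_{\mc T}|$. So the integrand is bounded in modulus by
\begin{equation}\label{Dbound}
C\eps\,e^{2K_{\mc T}}\min(1,\fm^e_{\mc T})^{3/4}.
\end{equation}
If $j$ is the highest generation of a cell of $\mc T$ with $x\in\hat\Delta$, then $e^{2K_{\mc T}(x)}\le4^j$. Hence $|D_{\mc T}|\le C\eps(|\mc T|+R)$.

Let $\rho_\Delta=\exp(\vartheta\iint v\,\dd W-\frac{\vartheta^2}2\iint v^2)$, the integrals being over the block of $\Delta$. Let $\rho_0$ be the density of the law of $X^{\rm low}/(1-\vartheta)$ with respect to that of $X^{\rm low}$, continued analytically in $\vartheta$. Put $\rho_{\mc T}=\rho_0\prod_{\mc T}\rho_\Delta$.

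The exponential martingale inequality and Lemma \ref{lem:gauss}(i) give, for fixed $r<\infty$ and small $\eps$,
\begin{equation}\label{rho}
\|\rho_{\mc T}\|_{L^r}\le e^{C\eps(|\mc T|+R)} .
\end{equation}
For fixed $c$, we define the holomorphic function of $(\gamma,\mu)$
\[
Z(\mc T)=\E\big[\rho_{\mc T}\,e^{-M^0-D_{\mc T}}\big].
\]
M\"obius inversion on the lattice of trees gives
\begin{equation}\label{mobius}
Z(\mc T)=\sum_{\mc T'\subset\mc T}A(\mc T'),\qquad A(\mc T)=\sum_{S\subset\partial\mc T}(-1)^{|S|}Z(\mc T\setminus S).
\end{equation}

\subsection{Separated leaves}
Let $\mc T\ne\emptyset$. To a cell with centre $z$ and generation $j$ attach the disc $B(z,10^3\cdot2^{-j})$. Go through the leaves from the smallest to the largest. Select a leaf if its disc misses the discs already selected.

Call the selected leaves $\Delta_1,\dots,\Delta_n$. They have centres $z_l$ and generations $j_l$, and we put $r_l=2^{-j_l}$. Order them so that each $z_l$ is a farthest remaining point from $\{z_1,\dots,z_{l-1}\}$. Let $d_l$ be the minimum of this distance and $10^3$, with $d_1=10^3$.

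Then $d_l$ is nonincreasing and $d_l\ge10^3r_l$. For $s\le10^3$, the points with $d_l\ge s$ are $s$-separated, and every $z_i$ is within $s$ of one of them. Let $\Delta_l^*=B(z_l,9r_l)$.

\begin{lemma}\label{lem:geom}
\textup{(i)} $\mc T$ is contained in a set of at most $C\sum_l\log(d_l/r_l)$ cells that depends only on the selected leaves.

\textup{(ii)} There are dyadic numbers $s_l\in[32r_l,d_l/4]$ with $\prod_ld_l/s_l\le C^n$ and with the following property. The annuli $\{s_l/2<|x-z_l|<s_l\}$ are disjoint from each other and from all the $\Delta^*_i$.
\end{lemma}

\begin{proof}
(i) A cell of $\mc T$ of generation $j$ lies within $C2^{-j}$ of some $z_i$ with $r_i\le2^{-j}$. Hence it lies within $C2^{-j}$ of some $z_l$ with $r_l\le2^{-j}\le d_l$.

(ii) Call a dyadic $s\in[32r_l,d_l/4]$ \emph{free} for $l$ if no $z_i$ satisfies $s/4\le|z_i-z_l|\le4s$. The scale $32r_l$ is free. Let $s_l$ be the largest free scale. The annulus of $l$ misses every $\Delta_i^*$, since $r_i\le10^{-3}|z_i-z_l|$ for $i\neq l$.

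Suppose that the annuli of $i\ne l$ meet, with $s_i\le s_l$. Freeness forces $|z_i-z_l|<s_l/4$, and then $s_i>s_l/4$. This contradicts $|z_i-z_l|\ge\min(d_i,d_l)\ge4s_i$.

If $s$ is not free for $l$, there is $i\ne l$ with $d_i\ge s/8$ and $|z_i-z_l|\le5s$. The later of the indices $i,l$ has $d\in[s/8,5s]$, and we charge the pair $(l,s)$ to it. Each index is charged at boundedly many scales, and by boundedly many $l$ at each scale. So there are at most $Cn$ pairs that are not free.
\end{proof}

\begin{lemma}\label{lem:tree}
There are $\kappa,C>0$ such that, for $\eps\le\eps_1$ with $\eps_1$ small,
\[
|A(\mc T)|\le C^{|\partial\mc T|}\Big(\frac\eps{\eps_1}\Big)^{|\partial\mc T|/C}e^{C\eps_1|\mc T|+CR-\gamma_0|c|}\prod_{l=1}^n\Big(\frac{r_l}{d_l}\Big)^{2+2\kappa}.
\]
\end{lemma}

\begin{proof}
Put $\zeta(q)=(2+\gamma_0^2/2)q-\gamma_0^2q^2/2$, so that $\zeta(q)-2=(q-1)(2-\gamma_0^2q/2)$. Since $\gamma_0<2$, we can choose $q\in(1,\frac32)$, $p>1$ and $\kappa>0$ with
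\[
pq<4/\gamma_0^2,\qquad\zeta(pq)/p\ge2+2\kappa .
\]

\emph{Step 1: order of vanishing.} Two leaves whose supports meet have the same generation. So there are at least $|\partial\mc T|/C$ leaves with disjoint supports. The alternating sum over these leaves factorises inside the expectation, and each factor vanishes at $\eps=0$. By the Schwarz lemma it suffices to prove the bound without the factor $(\eps/\eps_1)^{|\partial\mc T|/C}$.

\emph{Step 2: cancellation at first order.} In \eqref{mobius}, fix which unselected leaves are removed. This costs a factor $2^{|\partial\mc T|}$. Let $\mc T'$ be the tree obtained by removing these leaves and all the selected ones. The sum over the selected leaves equals
\[
\E\Big[\rho_{\mc T'}\,e^{-M^0(\Sigma\setminus\bigcup\Delta_l^*)-D'}\prod_l\Gamma_l\Big],\qquad\Gamma_l=\rho_{\Delta_l}e^{-a_l-b^1_l}-e^{-a_l-b_l^0}.
\]
Here $a_l=M^0(\Delta_l^*)$. The quantities $b^1_l$ and $b^0_l$ are the contributions of $\hat\Delta_l$ to $D_{\mc T'\cup\{\Delta_l\}}$ and to $D_{\mc T'}$. The quantity $D'$ is the rest of $D_{\mc T'}$.

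Let $\mc V_l$ be the set of cells outside $\mc T'$ whose supports meet $\hat\Delta_l$. They have generation at least $j_l$, so their supports lie in $\Delta^*_l$. Therefore $\Gamma_l$ is the only factor that depends on the noise in $\mc V_l$.

Let $\tilde b_l^i$ be $b_l^i$ without the indicator function. We claim that
\[
\Gamma_l'=\rho_{\Delta_l}(1-a_l-\tilde b_l^1)-(1-a_l-\tilde b_l^0)
\]
has mean zero with respect to the noise in $\mc V_l$. This follows from three facts.
\begin{itemize}
\item $\rho_{\Delta_l}$ has mean $1$, and $M^0(\Delta_l^*\setminus\hat\Delta_l)$ does not depend on $Y_{\Delta_l}$.
\item For either tree, $M^0(\hat\Delta_l)-\sum_e\int_{\hat\Delta_l}L^{e,0}$ has mean zero with respect to the cells of $\mc V_l$ outside that tree.
\item Adding $\Delta=\Delta_l$ multiplies $L^e$ by $\exp(e\gamma(Y_\Delta-\vartheta u_\Delta)-\frac{\gamma^2}2\E Y_\Delta^2)$. By Girsanov's formula, the product of this factor with $\rho_\Delta$ has mean $1$.
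\end{itemize}
So we may replace each $\Gamma_l$ by $\Gamma_l-\Gamma_l'$.

Let $\fm_l$ be the supremum of $\fm^ee^{|y|}$ over $\hat\Delta_l$, over both signs and over both trees. Since $\Delta_l$ is a leaf, $e^{2K}\asymp4^{j_l}$ on $\hat\Delta_l$. By \eqref{Dbound}, $|b_l^i|\le C\min(1,\fm_l)^{3/4}$. By \eqref{L}, $|b^i_l-\tilde b_l^i|\le C\fm_l^q$. Since $a_l\ge0$, Taylor's formula gives
\[
|\Gamma_l-\Gamma_l'|\le C(1+|\rho_{\Delta_l}|)(a_l+\fm_l)^q .
\]

\emph{Step 3: screening.} Put $\fm^e(z,j)=e^{e\gamma_0X_j(z)}2^{-(2+\gamma_0^2/2)j}$. Then
\[
a_l+\fm_l\le C\sum_e\fm^e(z_l,j_l)\,e^{C\mc G(z_l,j_l)}(1+N_l).
\]
Here $N_l$ is the normalised mass of $\Delta^*_l$ for the two chaos measures of the generations greater than $j_l$. Expand the product over $l$ and fix the signs $e_l$, at a cost $C^n$.

In the annulus of $l$ choose a disc $B_l$ of radius $s_l/8=2^{-j_l'}$, centred on the middle circle. Then
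\[
M^0(B_l)\ge C^{-1}\fm^{e_l}(z_l,j_l')\,e^{-C\mc G(z_l,j'_l)}N_l',
\]
where $N_l'$ is the normalised chaos mass of $B_l$ for the generations greater than $j_l'$. The $N_l'$ are independent, and all their negative moments are bounded.

Use $e^{-x/2}\le Cx^{-q}$ with $x=M^0(B_l)$. The integrand is then bounded by $C^ne^{|D'|}\Pi_1\Pi_2$, where
\begin{gather*}
\Pi_1=\prod_l\Big(\frac{\fm^{e_l}(z_l,j_l)}{\fm^{e_l}(z_l,j_l')}\,(1+N_l)\Big)^q,\\
\Pi_2=|\rho_{\mc T'}|\,e^{-M^0(B_1)/2}\prod_l(1+|\rho_{\Delta_l}|)\,e^{C\mc G(z_l,j_l)+C\mc G(z_l,j'_l)}(N_l')^{-q}.
\end{gather*}
The increments $X_{j_l}(z_l)-X_{j'_l}(z_l)$ and the variables $N_l$ use disjoint parts of the white noise. This is because $|z_i-z_l|\ge4\min(s_i,s_l)$ and the selected discs are disjoint. Therefore
\[
\|\Pi_1\|_{L^p}\le C^n\prod_l(r_l/s_l)^{\zeta(pq)/p}.
\]
Let $p'$ be the conjugate exponent. By H\"older's inequality, \eqref{rho} and Lemma \ref{lem:gauss}(ii),
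\[
\|\Pi_2\|_{L^{p'}}\le C^ne^{C\eps_1|\mc T|+CR-\gamma_0|c|}.
\]
The decay in $c$ comes from the negative moments of $M^0(B_1)$, using $s_1\ge C^{-n}$ and $\operatorname{Var}X^{\rm low}\le CR$. Lemma \ref{lem:geom}(ii) lets us replace $s_l$ by $d_l$, which finishes the proof.
\end{proof}

The same bound, with the empty product, holds for $\mc T=\emptyset$.

\subsection{Proof of Theorem \ref{thm:analytic}}
We first sum over trees. Take $\eps_1$ small and then $\eps/\eps_1$ small. Each leaf then carries a factor $\eta$, as small as we wish.

A tree is determined by its leaves. By Lemma \ref{lem:geom}(i), the sum over the unselected leaves and the factor $e^{C\eps_1|\mc T|}$ together cost at most $\prod_l(d_l/r_l)^\kappa$. It remains to sum $\prod_l\eta\,(r_l/d_l)^{2+\kappa}$ over the selected families.

If $d_l<10^3$, let the parent of $l$ be a nearest earlier index $i$. Then $d_l=|z_l-z_i|\in[r_i,d_i]$. Put $n_l=\lceil\log_2(d_l/r_l)\rceil$. Given the parent, the dyadic size of $d_l$ can be chosen in at most $n_i+1$ ways. Given this size and $n_l$, there are at most $C4^{n_l}$ possible cells.

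Let $\omega_h$ bound the total weight of the subtrees of height at most $h$ attached at a given place and scale. Then
\[
\omega_{h+1}\le C\eta\sum_{n\ge1}2^{-\kappa n}e^{(n+1)\omega_h}.
\]
For small $\eta$ this keeps $\omega_h\le\kappa/2$ for all $h$. The indices with $d_l=10^3$ have $O(R)$ possible places, so the whole sum is at most $e^{CR}$. We have shown that, on a neighbourhood $U$ independent of $R$,
\begin{equation}\label{sumA}
\sum_{\mc T}|A(\mc T)|\le e^{CR-\gamma_0|c|}.
\end{equation}

Let $\mc T_j$ consist of all cells of generation at most $j$. By \eqref{mobius} and \eqref{sumA}, $Z(\mc T_j)$ converges to a holomorphic function on $U$ with the same bound. We now identify this limit for real $(\gamma,\mu)$.

In that case $\rho_{\mc T_j}\P$ is a probability measure. By Girsanov's theorem, under this measure $(1-\vartheta)X_j+\vartheta y_j$ has the original law of $X_j$, with $c$ replaced by $(1-\vartheta)c$. So $\sum_e\int L^e_{\mc T_j}$ converges in law to $M$, taken at $(\gamma,\mu)$ and $(1-\vartheta)c$.

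Under the same measure $y_j$ is Gaussian, with damping factors $1-(1-\vartheta)\hat\kappa_j$, so its variance is still bounded. Since $\zeta(q)>2$, after shrinking $U$ we have
\[
4^j\,\E\sup_\Delta\big(\fm^e_{\mc T_j}e^{|y_j|}\big)^q\longrightarrow0
\]
uniformly over the cells $\Delta$ of generation $j$.

This has two consequences. First, the indicator function in $D_{\mc T_j}$ can be removed with an error that tends to $0$ in $L^1$. Second, $M^0-\sum_e\int L^{e,0}_{\mc T_j}\to0$ in $L^q$, by the von Bahr--Esseen inequality. Indeed, given $X_j$, this difference is a sum of centred variables with finite range of dependence.

Hence $e^{-M^0-D_{\mc T_j}}$ converges in law to $e^{-M}$. Its second moment is $Z(\mc T_j)$ with $\mu_0$ and $\mu$ doubled, which is bounded by \eqref{sumA} after shrinking $U$ again. So the means converge.

Finally, integrate over $c$ and multiply by the Jacobian $1-\vartheta$. With \eqref{torus} this proves the theorem.\qed

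\section{Proofs of the main theorems}\label{sec:end}

In this section we continue \eqref{energy} to all couplings and then deduce the gap.

\subsection{Proof of Theorem \ref{thm:energy}}
The kernel $\mc K$ is positive and has integral $1$. In terms of $f=\log Y+mL\cosh$, equation \eqref{TBA} reads
\[
f=\mc K*\log(1+e^{f-mL\cosh}).
\]
The right side is a strict contraction on every bounded subset of $C_b(\R)$. It preserves the set $0\le f\le-\log(1-e^{-mL})$. So the solution exists and is unique. By the implicit function theorem it is real analytic in $(\gamma,\mu)\in(0,2)\times(0,\infty)$.

By scaling we may take $L=2\pi$. Let $\lambda_*(\gamma,\mu)$ be the value of $\lambda_0$ predicted by \eqref{energy}, and write $\mc Z_R=\Tr e^{-R\bH}$. Join a point of the open set in Proposition \ref{prop:small} to the given point by a segment, parametrised by $s\in[0,1]$. Let $s_0>0$ be the supremum of the $s$ such that $\lambda_0=\lambda_*$ on $[0,s]$.

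The inequalities $\mc Z_{2R}/\mc Z_R\le e^{-R\lambda_*}\le\mc Z_R$ hold for $s<s_0$. By continuity they hold at $s_0$. Letting $R\to\infty$ gives $\lambda_0=\lambda_*$ at $s_0$.

Suppose that $s_0<1$, and put $f_R(s)=\mc Z_Re^{R\lambda_*}-1$. Since $\lambda_0$ is simple, there is $R_0$ with $f_{R_0}(s_0)<\frac12$. The same inequality holds on an interval $I=[s_0-\eta,s_0]$. On $I$ we have $f_R=\sum_{n\ge1}e^{-R(\lambda_n-\lambda_0)}$, so
\[
0\le f_R\le2^{-R/R_0}\qquad\text{for }R\ge R_0 .
\]

By Theorem \ref{thm:analytic}, $f_R$ is holomorphic and bounded by $e^{CR}$ on a fixed disc around $s_0$. The harmonic measure of $I$ in the slit disc tends to $1$ at $s_0$. By the two constants theorem, $f_R(s)\to0$ for all real $s$ close enough to $s_0$. Thus $\lambda_0=\lambda_*$ beyond $s_0$, a contradiction.\qed

\subsection{Proof of Theorem \ref{thm:gap}}
Let $g(L)=E_1(L)-E_0(L)$. We begin with the crude bound
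\begin{equation}\label{crude}
Lg(L)\ge g(1)>0\qquad(L\ge1).
\end{equation}
The model on the cylinder is a limit of even ferromagnetic lattice models; the chaos converges by \cite{Sh}. So the FKG and Griffiths inequalities hold \cite[Ch.~VIII]{Si}, and we can use the classical argument given there.

Let $c_t$ be the mean of the field at time $t$. If $F$ is a Lipschitz function of finitely many Fourier modes, then $Kc\pm F$ are increasing for some $K$. The FKG inequality gives $\operatorname{Cov}(F_0,F_t)\le K^2\langle c_0c_t\rangle$. So $\lambda_1-\lambda_0$ is the decay rate of $\langle c_0c_t\rangle$. By the second Griffiths inequality, $\langle c_0c_t\rangle$ is nonincreasing in $\mu$. Hence $\lambda_1-\lambda_0$ is nondecreasing in $\mu$, which is \eqref{crude}.

Now put
\[
\epsilon(L)=\frac{m^2L}{8\sin\delta}-E_0(L),\qquad s_L(R)=\sum_{n\ge1}e^{-R(E_n(L)-E_0(L))}.
\]
By Theorem \ref{thm:energy}, $\epsilon(L)=e^{-mL+o(L)}$. By \eqref{torus} and the modular identity for Dedekind's function, $\sum_ne^{-RE_n(L)}$ is symmetric in $L$ and $R$. Therefore
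\begin{equation}\label{modular}
R\epsilon(L)+\log(1+s_L(R))=L\epsilon(R)+\log(1+s_R(L)).
\end{equation}
In particular,
\begin{equation}\label{double}
1+s_{2L}(L)\le e^{2L\epsilon(L)}\,(1+s_L(2L)).
\end{equation}

Let $\alpha(L)=s_L(L)$, which is bounded on $[1,2]$. We have $\alpha(2L)\le s_{2L}(L)$, and $s_L(2L)\le e^{-g(1)}\alpha(L)$ by \eqref{crude}. So \eqref{double} gives $\alpha(L)\to0$.

Next use $s_L(2R)\le s_L(R)^2$ on both sides of \eqref{double}. This gives
\[
\alpha(2L)\le C\big(\alpha(L)^4+L^2\epsilon(L)^2\big).
\]
For large $L$ it follows that $-\log\alpha(2L)\ge\min(-3\log\alpha(L),\,2mL-o(L))$. Iterating, we get $\alpha(L)\le e^{-mL+o(L)}$. Since $e^{-Lg(L)}\le\alpha(L)$, we conclude that $\liminf g(L)\ge m$.

Finally take $R=L/2$ or $R=L/4$. Then $s_R(L)\le\alpha(R)^2$, so \eqref{modular} gives $s_L(R)=e^{-mR+o(L)}$. Since $s_L(L/2)\le e^{-Lg(L)/4}s_L(L/4)$, we obtain $\limsup g(L)\le m$.\qed

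\end{document}
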